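\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,enumerate,mathrsfs}
\usepackage{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Qlbar}{{\overline{\Q}_\ell}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\Xbar}{{\overline{X}}}
\newcommand{\pibar}{{\overline{\pi}}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\GL}{\operatorname{GL}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
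\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{setup}[equation]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Computing $\ell$-adic local systems and monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an unconditional algorithm that lists, up to twist, the geometrically irreducible $\ell$-adic local systems of given rank on a smooth variety of any dimension over a finite field, with ramification bounded by a given alteration. We also compute their monodromy groups, and the Sato--Tate law of any algebraic family of exponential sums over a finite field.
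\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite field of characteristic $p$, let $\ell\ne p$ be a prime, and let $X$ be a smooth geometrically connected quasi-projective $k$-variety. By a local system on $X$ we mean a lisse $\Qlbar$-sheaf.

Deligne proved that, up to twist, $X$ carries only finitely many irreducible local systems of given rank and bounded ramification \cite[Theorem~2.1]{EK12}. If $X$ is a curve, then they correspond to cuspidal automorphic representations \cite{Laf02}, and their Frobenius traces can be found as Hecke eigenvalues. If $\dim X\ge2$, then no automorphic description is available, and it is not known whether they come from geometry \cite[Question~1.4]{Dri12}. In every dimension, the distribution of the Frobenius traces is governed by the monodromy group, which has been determined for many special families by arguments adapted to each one.

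Starting from equations for $X$, can one find all these local systems, and their monodromy groups? There are two difficulties. A local system is an infinite tower of covers, of which an algorithm sees only finitely many levels; with no motive to search for, it is unclear how one could ever confirm that a local system exists. Also, its monodromy group is the Zariski closure of a set of matrices known only to finite $\ell$-adic precision, and approximations alone never show that a polynomial vanishes.

We answer both questions affirmatively. Given $X$, a rank $n$, and an alteration $X'\to X$, we list up to twist the geometrically irreducible local systems of rank $n$ that become tame on $X'$, with their exact Frobenius polynomials (Theorem~\ref{T:list}). For projective $X$ no alteration is needed, and we obtain all the geometrically irreducible local systems of rank $n$. We know of no earlier algorithm even for counting those of rank $2$ on projective surfaces. We then compute the geometric and arithmetic monodromy groups of any direct sum of these local systems, component groups included (Theorem~\ref{T:monodromy}). It follows, for example, that one can decide whether a local system on a curve in a projective $X$ extends to $X$ (Corollary~\ref{C:count}), and whether a given semisimple group occurs as a monodromy group (Corollary~\ref{C:inverse}).

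Together, the two algorithms decompose any algebraic family of exponential sums or point counts, over a dense open subset of the base, into traces of irreducible local systems, and find the limiting joint distribution of these traces (Theorem~\ref{T:sums}). The fibers may be singular and need not be proper. In particular, the geometric monodromy group of any smooth proper family over $X$ is computable (Corollary~\ref{C:family}).

The certificate of existence is an inequality for the number of Frobenius-fixed classes in certain finite cohomology groups. A representation modulo a high power of $\ell$ that satisfies it can be corrected to an $\ell$-adic representation by Newton's method. By the theory of weights, every local system that we seek satisfies it at some level. For monodromy groups, we attach to the possible answers finitely many disjoint closed varieties, and compute an $\ell$-adic point lying on the correct one. To locate that point, we only need to verify that certain polynomials do \emph{not} vanish there.

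The algorithms use unbounded searches, and we give no estimate for their running time.

\section{Previous approaches}

Earlier work treats parts of these problems.
\begin{itemize}
\item On curves, local systems can be counted by automorphic methods. Deligne conjectured the shape of the answer \cite{Del15}, and H.~Yu proved a formula for projective curves in every rank \cite{Yu23}. For liftable varieties of any dimension, T.~Abe and H.~Yu express the corresponding count of tame isocrystals as a trace on the cohomology of a $p$-adic analytic space \cite{AY26}.
\item In higher dimension, Deligne's finiteness theorem is proved by showing that a moduli space built from all the curves on $X$ is of finite type \cite{EK12}. Drinfeld gave a criterion for the existence of a local system with prescribed Frobenius polynomials \cite[Theorem~2.5]{Dri12}. It too involves all the curves on $X$, so it is not a finite test.
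\item Monodromy groups of many exponential sums have been found from local monodromy \cite{Kat88,Kat90} or from low moments \cite{Kat05}. A.~Rojas-Le\'on gave an effective test for whether the monodromy group of a geometrically irreducible local system is finite \cite{RL22}.
\item The dimensions of the invariants of a connected semisimple subgroup of $\GL_n$ in all representations of $\GL_n$ determine the subgroup up to isomorphism, but in general not up to conjugacy \cite{LP90}.
\item There are algorithms for differential Galois groups \cite{Hru02} and for Zariski closures of groups generated by matrices with algebraic entries \cite{DJK05}. Their input is exact. As in \cite{Hru02}, we combine degree bounds for algebraic groups with elimination theory.
\item \'Etale cohomology with finite coefficients is computable: see \cite[Section~7.2]{PTvL15} for characteristic $0$ and \cite{MO15} for the general case. B.~Poonen, D.~Testa, and R.~van Luijk obtain bounds on the rank of the group of Tate classes by counting Galois invariants in these groups \cite[Lemma~5.5]{PTvL15}. Our certificate is a count of the same kind.
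\end{itemize}
That weights make arithmetic local systems rigid is well known; see \cite{Lit21}, \cite[Section~8]{EK22}, and \cite{AY26}. Lifting arguments in which a representation is modified at a bounded distance below the current precision appear in \cite{FKP21}.

\section{Notation}\label{S:notation}

Let $q=\#k$, let $\kbar$ be an algebraic closure of $k$, and let $k_r\subset\kbar$ be the extension of degree $r$. Let $F$ be the geometric Frobenius of $k$. For $X$ as above, let $\Xbar=X\times_k\kbar$, let $\pi=\pi_1(X)$, and let $\pibar=\pi_1(\Xbar)$. Homomorphisms and cochains on profinite groups are continuous. Fix embeddings $\Qbar\subset\Qlbar$ and $\iota\colon\Qbar\to\C$.

We identify a local system $V$ with a representation of $\pi$. The word \defi{geometric} refers to its restriction to $\pibar$. A \defi{twist} of $V$ is its tensor product with a character of $\pi/\pibar$. Two geometrically irreducible local systems are twists of each other if and only if they are geometrically isomorphic. The \defi{geometric} and \defi{arithmetic monodromy groups} are the Zariski closures of the images of $\pibar$ and $\pi$ in $\GL(V)$.

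For a closed point $x$ with residue field of size $q_x$, the \defi{Frobenius polynomial} $f_{V,x}$ is the characteristic polynomial of the geometric Frobenius at $x$. For $x\in X(k_r)$, let $t_V(x)$ be the trace of the geometric Frobenius of $k_r$ at $x$. Call $V$ \defi{pure of weight $0$} if the roots of all the $f_{V,x}$ are algebraic and all their complex conjugates have absolute value $1$.

A \defi{ramification datum} is a dominant, generically \'etale morphism $\phi\colon X'\to X$, where $X'$ is the complement of a strict normal crossings divisor $D$ in a smooth connected projective $k$-variety $P$. A homomorphism from $\pi$ is \defi{$\phi$-tame} if its pullback to $X'$ is tamely ramified along $D$. If $X$ is projective and $\phi$ is the identity, then this is no condition. By \cite[Theorem~4.1]{dJ96}, for each connected finite \'etale cover of $X$ there is a ramification datum factoring through it, and one can be found by search. Every local system has pro-$\ell$ monodromy on some such cover, so it is $\phi$-tame for some $\phi$.

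If $E$ is a finite extension of $\Q_\ell$, then $O$ is its ring of integers, $\varpi$ is a uniformizer, and $O_m=O/\varpi^mO$.

\section{Group-theoretic lemmas}

\begin{lemma}\label{L:Hensel}
Let $\Gamma$ be a profinite group, and let $\chi\colon\Gamma\to O^\times$ be a character of finite order. Let $c\ge0$ and $m\ge2c+1$. Let $\tau\colon\Gamma\to\GL_n(O_m)$ be a homomorphism of determinant $\chi$. Let $\Gamma$ act on $\fs=\mathfrak{sl}_n(O_{c+1})$ by conjugation through $\tau$.
\begin{enumerate}[\upshape (a)]
\item Suppose that $\varpi^c\HH^2(\Gamma,\fs)=0$. Then there is a homomorphism $\tau'\colon\Gamma\to\GL_n(O_{m+1})$ of determinant $\chi$ with $\tau'\equiv\tau\pmod{\varpi^{m-c}}$. This step can be repeated indefinitely, whatever choices are made. The resulting sequence converges to a homomorphism $\rho\colon\Gamma\to\GL_n(O)$ of determinant $\chi$ with $\rho\equiv\tau\pmod{\varpi^{m-c}}$.
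\item Suppose that $\varpi^c\HH^1(\Gamma,\fs)=0$. Then any two lifts of $\tau$ to $\GL_n(O)$ of determinant $\chi$ are conjugate.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $m-c\ge c+1$ and $2(m-c)\ge m+1$.
\begin{enumerate}[\upshape (a)]
\item Choose a locally constant map $f\colon\Gamma\to\GL_n(O)$ lifting $\tau$ with $\det f=\chi$. Write
\[
 f(\gamma)f(\gamma')=\bigl(1+\varpi^m z(\gamma,\gamma')\bigr)f(\gamma\gamma').
\]
Modulo $\varpi^{c+1}$, the function $z$ is a $2$-cocycle with values in $\fs$. By hypothesis, there is a cochain $u\colon\Gamma\to\fs$ with
\[
 \varpi^cz(\gamma,\gamma')=u(\gamma)+\gamma u(\gamma')-u(\gamma\gamma').
\]
Then $\tau'(\gamma)=(1-\varpi^{m-c}u(\gamma))f(\gamma)$ is a homomorphism modulo $\varpi^{m+1}$, and its determinant is $\chi$. Any $\tau'$ as in the statement agrees with $\tau$ modulo $\varpi^{c+1}$, so it defines the same module $\fs$, and the hypothesis persists. The successive corrections tend to $0$ uniformly.
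\item Let $\rho$ and $\rho'$ be two lifts, and write $\rho'=(1+\varpi^mz)\rho$. Modulo $\varpi^{c+1}$, the function $z$ is a $1$-cocycle with values in $\fs$, so $\varpi^cz(\gamma)=u-\gamma u$ for some $u\in\fs$. Lift $u$ to $M_n(O)$, and let $g=1+\varpi^{m-c}u$. Then $g\rho g^{-1}\equiv\rho'\pmod{\varpi^{m+1}}$. Repeat with $m+1$ in place of $m$. The product of the conjugating matrices converges.\qedhere
\end{enumerate}
\end{proof}

The next lemma is a variant of Minkowski's lemma on finite linear groups (cf.\ \cite[Lemma~4.1]{PTvL15}).

\begin{lemma}\label{L:components}
Let $G$ be the Zariski closure of a subgroup $\Gamma\le\GL_n(O)$. Then $\#(G/G^0)$ divides $\#\GL_n(O/\ell^2O)$.
\end{lemma}

\begin{proof}
The group $\Gamma$ surjects onto $G/G^0$, so it is enough to prove that each $\gamma\in\Gamma$ with $\gamma\equiv1\pmod{\ell^2}$ lies in $G^0$. The entries of $\gamma^t=\sum_j\binom tj(\gamma-1)^j$ are power series in $t$ whose coefficients tend to $0$. If a polynomial $f$ vanishes on $G^0$, then $f(\gamma^t)=0$ for every positive multiple $t$ of $\#(G/G^0)$. By Strassman's theorem, $f(\gamma^t)$ is identically $0$. Set $t=1$.
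\end{proof}

For the rest of this section, work over an algebraically closed field of characteristic $0$. Let $L=\GL_{n_1}\times\dots\times\GL_{n_s}\le\GL_n$, where $n=\sum n_i$. Fix $\nu\ge1$. Let $R$ be the space of polynomials of degree at most $\Delta=\nu n^{3n^2}$ on $M_n$, with $\GL_n$ acting by right translation. Let $W=\End R$. For a reductive subgroup $H\le L$, not necessarily connected, let $\eps_H\in\End W$ be the unique $H$-equivariant projector onto $W^H$.

\begin{lemma}\label{L:stabilizer}
Let $G\le L$ be a closed subgroup with at most $\nu$ components such that $G^0$ is semisimple. Then $G=\{g\in L:g\eps_G=\eps_G\}$.
\end{lemma}

\begin{proof}
The Lie algebra of $G$ has a basis $N_1,\dots,N_u$ of nilpotent matrices, and $u\le n^2$. The map $(t_i)\mapsto\prod\exp(t_iN_i)$ from $\mathbb A^u$ to $G^0$ is dominant, and is given by polynomials of degree at most $n^3$. Since the determinant has finite order on $G$, the group $G$ is closed in $M_n$. By B\'ezout's theorem, its degree is at most $\Delta$. Hence $G$ is the zero set of the subspace $I\subset R$ of polynomials vanishing on it.

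Choose a $G$-equivariant projector of $R$ onto $I$. It is an element of $W^G$. If $g\eps_G=\eps_G$, then $g$ commutes with this projector, so $gI=I$. Then $f(g)=(gf)(1)=0$ for all $f\in I$, so $g\in G$. The other inclusion is clear.
\end{proof}

For $\eps\in\End W$, let $H_\eps=\{g\in L:g\eps=\eps\}$. Let $\Sigma$ be the set of $\eps$ such that
\begin{equation}\label{E:Sigma}
 \eps^2=\eps,\quad \im\eps=W^{H_\eps},\quad \eps g=\eps\ \text{ for all $g\in H_\eps$},\quad\text{and $\Lie H_\eps$ is semisimple}.
\end{equation}
Here the zero Lie algebra counts as semisimple. Since $\Lie H_\eps=\{A\in\Lie L:A\eps=0\}$, these are first-order conditions with coefficients in $\Q$. If $\eps\in\Sigma$, then $\eps=\eps_{H_\eps}$. If $G$ is as in Lemma~\ref{L:stabilizer}, then $\eps_G\in\Sigma$.

\begin{lemma}\label{L:orbits}
The set $\Sigma$ is a finite union of Zariski closed orbits for the conjugation action of $L$.
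\end{lemma}

\begin{proof}
We may work over $\C$. The groups $H_\eps$ are fibers of a morphism of finite type, so their numbers of components are bounded. By the representation theory of semisimple groups, there are finitely many $L$-conjugacy classes of connected semisimple subgroups $H^0\le L$. For each of them, the finite subgroups of bounded order in $N_L(H^0)/H^0$ form finitely many conjugacy classes, because homomorphisms from finite groups to algebraic groups are rigid \cite{Wei64}. Since $H_\eps$ determines $\eps\in\Sigma$, there are finitely many orbits.

Let $U=\prod U(n_i)$, and fix a $U$-invariant positive definite Hermitian form on $W$. Let $\eps\in\Sigma$ have rank $w$. After conjugation, a maximal compact subgroup of $H_\eps$ lies in $U$. Then $\eps$ is an orthogonal projector, so its Hilbert--Schmidt norm is $\sqrt w$. Every idempotent of rank $w$ has norm at least $\sqrt w$. Thus $\eps$ has minimal norm in its orbit, and the orbit is closed by the theorem of Kempf and Ness \cite{KN79}.
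\end{proof}

\section{Upper bound on the field of coefficients}

\begin{setup}\label{Setup}
Let $X$ be a smooth geometrically connected quasi-projective $k$-variety of dimension $d\ge1$. Let $\ell\ne p$ be a prime, and let $\phi\colon X'\to X$ be a ramification datum. For $n,e\ge1$, let $\calL(n,e)$ be the set of isomorphism classes of geometrically irreducible $\phi$-tame local systems $V$ of rank $n$ with $(\det V)^e=1$.
\end{setup}

We use the following results.

\begin{theorem}[Deligne, Lafforgue, Drinfeld]\label{T:known}
Let $V$ be a local system of rank $n$ on $X$.
\begin{enumerate}[\upshape (a)]
\item If $V$ is pure of weight $0$, then $V$ is geometrically semisimple, and its geometric monodromy group has semisimple identity component. The eigenvalues of $F$ have weight at most $i$ on $\HH^i_c(\Xbar,V)$ and weight at least $i$ on $\HH^i(\Xbar,V)$.
\item If $V\in\calL(n,e)$, then $V$ is pure of weight $0$, and $q_x^n\alpha$ is an algebraic integer for every root $\alpha$ of $f_{V,x}$.
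\item If $V\in\calL(n,e)$ and $\sigma\in\Aut\Qlbar$, then there is a $\phi$-tame local system $V^\sigma$ with Frobenius polynomials $\sigma(f_{V,x})$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), see \cite[3.4.1(iii), 1.3.9, 3.3.4, and 3.3.5]{Del80}. For (b), see \cite[VII.6 and VII.7]{Laf02} together with \cite[1.5--1.9]{Del12}. In (c), the existence of $V^\sigma$ follows from \cite[Th\'eor\`eme~3.1]{Del12} and \cite[Theorem~1.1]{Dri12}. It is $\phi$-tame because tameness on $X'$ can be tested on curves \cite[Theorem~4.4]{KS10}, where it is shared by compatible local systems \cite[Th\'eor\`eme~9.8]{Del73}.
\end{proof}

For $V$ and $V'$ pure of weight $0$, define
\[
 \langle V,V'\rangle_r=q^{-rd}\sum_{x\in X(k_r)}\iota t_V(x)\,\overline{\iota t_{V'}(x)}.
\]

\begin{lemma}\label{L:orthogonality}
Let $V$ and $V'$ be pure of weight $0$, and let $b\ge\sum_i\dim\HH^i(\Xbar,\End V)$.
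\begin{enumerate}[\upshape (a)]
\item If $V$ is geometrically irreducible, then for all $r\ge1$ we have
\begin{equation}\label{E:moment}
 |\langle V,V\rangle_r-1|\le bq^{-r/2}.
\end{equation}
Conversely, if $\langle V,V\rangle_r\to1$, then $V$ is geometrically irreducible.
\item If $V$ and $V'$ are geometrically irreducible and not geometrically isomorphic, then $\langle V,V'\rangle_r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=V\otimes V'^\vee$. Then $\HH^{2d}_c(\Xbar,A)=A_{\pibar}(-d)$. The trace formula and Theorem~\ref{T:known}(a) give
\[
 \bigl|\langle V,V'\rangle_r-\iota\tr(F^r\mid A_{\pibar})\bigr|\le q^{-r/2}\sum_i\dim\HH^i_c(\Xbar,A).
\]
With Schur's lemma and Poincar\'e duality, this yields (b) and \eqref{E:moment}. For the converse, take $V'=V$. The eigenvalues of $F$ on $A_{\pibar}$ have absolute value $1$, so $\dim A_{\pibar}$ is a limit point of the traces of $F^r$. Hence this dimension is $1$. Since $V$ is geometrically semisimple, it is geometrically irreducible.
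\end{proof}

The next lemma makes explicit the usual proof of finiteness on curves \cite[Section~4.3]{EK12}, which rests on \cite{Har74}.

\begin{lemma}\label{L:curve}
Given a smooth geometrically connected curve $C$ over a finite field and $r\ge1$, one can compute an upper bound for the number of irreducible tame local systems of rank $r$ on $C$ up to twist.
\end{lemma}

\begin{proof}
Let $g$ be the genus of the smooth completion of $C$, let $S$ be the reduced boundary divisor, and let $N=rS$. Fix an id\`ele $a$ of degree $1$. Each twist class has a member whose determinant is trivial on $a$. Its Artin conductor is at most $N$. By \cite{Laf02} and \cite{JPSS81}, it corresponds to a cuspidal representation of $\GL_r$ with a nonzero vector fixed by $a$ and by the principal congruence subgroup of level $N$. So it suffices to bound the size of the support of such cusp forms. We view them as functions on the set of rank $r$ vector bundles $\EE$ with level $N$ structure and $0\le\deg\EE<r$.

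Let $\gamma=2g+\deg N$. Suppose that two consecutive Harder--Narasimhan slopes of $\EE$ differ by more than $\gamma$, and let $\EE'$ be the corresponding subbundle. By Serre duality, $\Ext^1(\EE/\EE',\EE'(-N))=0$. The constant term of a form along the parabolic defined by $\EE'$ is an average indexed by this group, so here it equals the value of the form. Hence cusp forms vanish at $\EE$.

The remaining bundles have all their slopes in $[-r\gamma,1+r\gamma]$. Twist them by $\mathscr A^{2g+r\gamma}$, where $\mathscr A$ is a line bundle of degree $1$. They become globally generated, with $\HH^1=0$, so they are quotients of trivial bundles of computably bounded rank. Each kernel has nonpositive slopes and computably bounded degree, so the same argument applies to it. Thus each twisted bundle is the cokernel of a matrix of computably bounded size whose entries are sections of a known power of $\mathscr A$. Count these matrices, and multiply by the number of level $N$ structures on a bundle.
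\end{proof}

We fix some choices on $X'=P-D$. Extending the constant field of $P$ does not affect $\phi$-tameness. By Bertini's theorem, we may therefore assume that $P$ is geometrically connected over a finite field $k'$, is embedded in a projective space, and comes with linear subspaces $\Lambda\subset\Lambda_1$ of codimensions $d$ and $d-1$ such that
\begin{itemize}
\item $\Lambda$ meets $P$ transversely in $k'$-points of $X'$, and
\item $\Lambda_1$ meets $P$ in a smooth curve transverse to $D$.
\end{itemize}
Such data can be found by search. Let $C=\Lambda_1\cap X'$. By the tame Lefschetz theorem (\cite[Appendix~C]{Dri12} or \cite[Theorem~1.1]{EKi16}), the geometric fundamental group of $C$ surjects onto the geometric tame fundamental group of $X'$.

\begin{proposition}\label{P:bounds}
Given the data of Setup~\ref{Setup}, one can compute
\begin{enumerate}[\upshape (a)]
\item an integer $e_0$ such that every geometrically irreducible $\phi$-tame local system of rank $n$ has a twist in $\calL(n,e_0)$,
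\item an integer $N\ge\#\calL(n,e)$,
\item a finite extension $E$ of $\Q_\ell$ such that every member of $\calL(n,e)$ comes from a homomorphism $\pi\to\GL_n(O)$, and
\item for each closed point $x$, a finite set $\calP_x\subset\Qbar[T]$ of monic polynomials of degree $n$ that contains $f_{V,x}$ for all $V\in\calL(n,e)$, and such that all complex conjugates of the roots of its members have absolute value $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\overline\Pi$ be the image of $\pibar$ in the largest $\phi$-tame quotient of $\pi$. Let $H\le\overline\Pi$ be the image of the geometric fundamental group of $C$. Its index is at most $\delta=\deg\phi$.
\begin{enumerate}[\upshape (a)]
\item By class field theory, the geometric order of a tame character of $\pi_1(C)$ divides the order $j$ of the degree $0$ ray class group of $C$ modulo its reduced boundary. Let $e_0=\delta!\,j$. Then $(\det V)^{e_0}$ is geometrically trivial, and a twist of $V$ makes it trivial.
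\item Let $V\in\calL(n,e)$, and let $A$ be an irreducible $H$-subrepresentation of $V$. The Frobenius of $k'$ permutes the at most $n$ isomorphism classes of such subrepresentations. So $A$ descends to a Weil sheaf on $C\times_{k'}k'_{n!}$, and after a twist to a local system \cite[Proposition~4.3]{EK12}. Lemma~\ref{L:curve} gives a bound $N_1$ for the number of possible $A$. The restriction of $V$ to $\overline\Pi$ is an $n$-dimensional irreducible quotient of $\Ind_H^{\overline\Pi}A$, which has dimension at most $\delta n$. So each $A$ accounts for at most $\delta$ geometric isomorphism classes. Each of these contains at most $ne$ members of $\calL(n,e)$. Take $N=ne\delta N_1$.
\item By Theorem~\ref{T:known}(c), Chebotarev's theorem, and Lemma~\ref{L:orthogonality}(a) applied with $\iota$ and $\iota\sigma$, the group $\Aut\Qlbar$ acts on $\calL(n,e)$. Hence for each $V\in\calL(n,e)$, the coefficients of the $f_{V,x}$ generate a number field of degree at most $N$. Let $E_0$ be the compositum of the extensions of $\Q_\ell$ of degree at most $N$; it is finite, and computable by Krasner's lemma. By Chebotarev's theorem, the character of $V$ takes values in $E_0$. Let $E$ be the unramified extension of $E_0$ of degree $n$. It splits every central simple $E_0$-algebra of degree $n$, so $V$ is defined over $E$. By compactness, $\pi$ preserves a lattice.
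\item Take the polynomials each of whose roots $\alpha$ has degree at most $nN$ over $\Q$, has all its conjugates on the unit circle, and is such that $q_x^n\alpha$ is integral. The minimal polynomial of $q_x^n\alpha$ has bounded degree and bounded integer coefficients, so these $\alpha$ can be listed.\qedhere
\end{enumerate}
\end{proof}

\section{A certificate of existence}

Keep Setup~\ref{Setup}, and let $E$ be any finite extension of $\Q_\ell$.

\begin{definition}\label{D:certified}
Let $\tau$ be a homomorphism from $\pi$ to $\GL_n(O)$, or to $\GL_n(O_m)$ for some $m>c$. Let $\fs$ be $\mathfrak{sl}_n(O_{c+1})$ with the conjugation action of $\pi$, viewed also as a sheaf on $X$. Call $\tau$ \defi{$c$-certified} if
\begin{enumerate}[\upshape (i)]
\item the $O$-span of $\tau(\pibar)$ in $M_n(O_{c+1})$ contains $\varpi^cM_n(O_{c+1})$, and
\item $\prod_{i=0}^2\#\HH^i(\Xbar,\fs)^F\le\#O_c$.
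\end{enumerate}
\end{definition}

These conditions depend only on $\tau$ modulo $\varpi^{c+1}$.

\begin{proposition}\label{P:complete}
If $\rho\colon\pi\to\GL_n(O)$ defines a member of $\calL(n,e)$, then $\rho$ is $c$-certified for all large $c$.
\end{proposition}

\begin{proof}
By Burnside's theorem, $\rho(\pibar)$ spans $M_n(E)$, so (i) holds for large $c$.

Let $T^i=\HH^i(\Xbar,\mathfrak{sl}_n(O))$, a finitely generated $O$-module. Schur's lemma gives $T^0=0$. For $i\ge1$, the weights of $T^i\otimes E$ are at least $i$, by Theorem~\ref{T:known}(a,b). So $T^i/(F-1)T^i$ is finite for every $i$. We have exact sequences
\[
 0\to T^i/\varpi^{c+1}T^i\to\HH^i(\Xbar,\fs)\to T^{i+1}[\varpi^{c+1}]\to0.
\]
On a finite group, the kernel and cokernel of $F-1$ have the same order. Hence
\[
 \#\HH^i(\Xbar,\fs)^F\le\#\bigl(T^i/(F-1)T^i\bigr)\cdot\#T^{i+1}_{\mathrm{tors}}.
\]
The right side does not depend on $c$, so (ii) holds for large $c$.
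\end{proof}

\begin{proposition}\label{P:sound}
Let $\chi\colon\pi\to O^\times$ satisfy $\chi^e=1$. Let $m\ge3c+1$, and let $\tau\colon\pi\to\GL_n(O_m)$ be $\phi$-tame and $c$-certified, of determinant $\chi$. Then Lemma~\ref{L:Hensel}(a) applies to $\tau$, and the resulting homomorphism $\rho_\tau\colon\pi\to\GL_n(O)$ defines a member of $\calL(n,e)$. Every lift of $\tau$ to $\GL_n(O)$ of determinant $\chi$ is conjugate to $\rho_\tau$.
\end{proposition}

\begin{proof}
For $j=1,2$, the group $\HH^j(\pi,\fs)$ injects into $\HH^j(X,\fs)$. By the Hochschild--Serre spectral sequence and (ii),
\[
 \#\HH^j(X,\fs)=\#\HH^{j-1}(\Xbar,\fs)^F\cdot\#\HH^j(\Xbar,\fs)^F\le\#O_c.
\]
So $\varpi^c$ kills $\HH^1(\pi,\fs)$ and $\HH^2(\pi,\fs)$. Lemma~\ref{L:Hensel}(a) produces $\rho_\tau$, with $\rho_\tau\equiv\tau\pmod{\varpi^{2c+1}}$. The kernel of $\GL_n(O)\to\GL_n(O_1)$ is pro-$\ell$ and wild inertia groups are pro-$p$, so $\rho_\tau$ is $\phi$-tame. By (i) and Nakayama's lemma, the span of $\rho_\tau(\pibar)$ contains $\varpi^cM_n(O)$, so $\rho_\tau$ is geometrically irreducible. For the last claim, apply Lemma~\ref{L:Hensel}(b) to $\tau$ modulo $\varpi^{2c+1}$.
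\end{proof}

\section{Computing with finite coefficients}

\subsection{Representing the input and output}

Varieties and morphisms are given by equations. We use freely the basic algorithms of effective algebraic geometry, such as those for normalization, irreducible components, and smoothness \cite[Part~II]{MO15}, and also quantifier elimination for algebraically closed fields. We choose the embeddings of $\Qbar$ into $\C$ and $\Qlbar$ to be computable, by extending them to one generator at a time. A field $E$ is given by a dense number field in it.

Let $K$ be the function field of $X$, and fix a computable separable closure $K^{\mathrm{sep}}$. A homomorphism from $\pi$ to a finite group is given by a finite Galois extension $M\subset K^{\mathrm{sep}}$ of $K$ and a homomorphism from $\Gal(M/K)$. From this one can compute the corresponding cover of $X$, the image of $\pibar$, and the Frobenius class at any closed point.

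\begin{definition}
An \defi{effective local system} is a homomorphism $\rho\colon\pi\to\GL_n(O)$ with Frobenius polynomials in $\Qbar[T]$, together with two algorithms: one returning $\rho$ modulo $\varpi^m$ for any $m$, and one returning the exact Frobenius polynomial at any closed point.
\end{definition}

Direct sums, tensor products, duals, and symmetric powers of effective local systems are effective.

\subsection{Tame covers}

We need to list covers and to know when the list is complete.

\begin{lemma}\label{L:curve covers}
Let $\Omega$ be the algebraic closure of a finitely generated field. Given a smooth connected curve $B$ over $\Omega$ and $m\ge1$, one can compute a connected finite \'etale Galois cover $Z\to B$ over which every tame cover of $B$ of degree at most $m$ splits.
\end{lemma}

\begin{proof}
Denote smooth completions by a superscript $+$. Let $Y\to B$ be a connected tame cover of degree at most $m$. The Riemann--Hurwitz formula bounds the genus $g$ of $Y^+$. A line bundle of degree $2g+1$ embeds $Y^+$ in $B^+\times\PP^{g+1}$ as a curve of computably bounded degree, so $Y^+$ is defined by equations of computably bounded degree. That such equations define a smooth connected curve, finite of degree at most $m$ over $B^+$, \'etale over $B$, and tamely ramified, is a first-order condition on their coefficients.

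For a given $Z$, the graph of any $B^+$-morphism $Z^+\to Y^+$ also has computably bounded degree. Hence the assertion that $Z$ dominates every such $Y$ is a first-order sentence over $\Omega$, and can be decided. Run through the connected Galois \'etale covers $Z\to B$ until it is true. This happens eventually, because the tame fundamental group of $B$ is topologically finitely generated \cite[XIII.2.12]{SGA1}.
\end{proof}

\begin{proposition}\label{P:covers}
Given $X$, $\phi$, and a finite group $\Gamma$, one can list all $\phi$-tame homomorphisms $\pi\to\Gamma$.
\end{proposition}

\begin{proof}
Let $m=\#\Gamma$. Projection from $\Lambda$ makes the function field $K'$ of $X'$ an extension of $K_0=k'(\PP^{d-1})$. The generic linear space of codimension $d-1$ containing $\Lambda$ meets $X'$ in a smooth geometrically connected curve $B$ over $K_0$ with function field $K'$. Choose $x\in\Lambda\cap X'$. It gives a $K_0$-point of $B$ whose image in $X'$ is the $k'$-point $x$.

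Apply Lemma~\ref{L:curve covers} to $B$ over an algebraic closure of $K_0$. Descend $Z$, together with a point $z$ above $x$, to a finite extension $K_1$ of $K_0$ containing $k'_{m!}$. Let $Y\to X'$ be a tame cover of degree at most $m$. Its pullback to $Z$ is geometrically split, so it comes from an \'etale $K_1$-algebra. Restricting to $z$ shows that this algebra is the base change of the fiber $Y_x$, which splits over $k'_{m!}$. Thus $Y$ splits over the function field $K_1(Z)$, a finite extension of $K$.

Let $M$ be the Galois closure of the maximal separable subextension of $K_1(Z)/K$. We have shown that every $\phi$-tame homomorphism $\pi\to\Gamma$ factors through $\Gal(M/K)$. List all homomorphisms $\Gal(M/K)\to\Gamma$. Keep those that are unramified on $X$ and become tame along $D$, which can be tested by normalizing $X$ and $P$ in the corresponding fields.
\end{proof}

\subsection{Frobenius on \'etale cohomology}

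We rely on the following theorem.

\begin{theorem}[{Madore and Orgogozo \cite[Th\'eor\`eme~0.9]{MO15}}]\label{T:MO}
Given a morphism $f$ of varieties over $\kbar$ and a constructible sheaf $\FF$ of $\ell$-power torsion on its source, one can compute the sheaves $R^if_*\FF$, functorially in $\FF$, and the sheaves $R^if_!\FF$.
\end{theorem}

This statement is over $\kbar$. To obtain the action of Frobenius, we use a search through \v Cech cochains that is stopped by knowing the order of the cohomology group, as in \cite[Section~7.2]{PTvL15}.

\begin{lemma}\label{L:Frobenius}
Given a constructible sheaf $\MM$ of $\Z/\ell^a\Z$-modules on $X$ and $i\ge0$, one can compute $\#\HH^i(\Xbar,\MM)^F$.
\end{lemma}

\begin{proof}
Embed $\MM$ in an injective sheaf of $\Z/\ell^a\Z$-modules on $X$. That sheaf is acyclic on $\Xbar$, and is the filtered union of its constructible subsheaves \cite[IX.2.9]{SGA4}. The cohomology of $\MM$ is finite, so $\MM$ embeds in a constructible sheaf $\NN$ on $X$ such that $\HH^j(\Xbar,\MM)\to\HH^j(\Xbar,\NN)$ is zero for $1\le j\le i$. Theorem~\ref{T:MO} lets us test this property, so we can find $\NN$ by search. Repeating with the quotient gives exact sequences
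\[
 0\to\MM^u\to\NN^u\to\MM^{u+1}\to0\qquad(0\le u<i)
\]
on $X$, with $\MM^0=\MM$. Their connecting maps compose to an $F$-equivariant surjection
\[
 \partial\colon\HH^0(\Xbar,\MM^i)\to\HH^i(\Xbar,\MM).
\]
Both orders are known by Theorem~\ref{T:MO}. We can list the sections in the source, and compute the action of $F$ on them.

Since $X$ is quasi-projective, \v Cech cohomology agrees with \'etale cohomology \cite[Corollary~4.2]{Art71}. So for each section $s$, we can find a \v Cech cocycle representing $\partial s$ by searching for successive lifts on \'etale covers. Search in parallel for expressions of these cocycles as coboundaries on refinements. The search succeeds exactly for $s\in\ker\partial$, and we stop once $\#\ker\partial$ sections have been found. This determines the target of $\partial$ with its action of $F$.
\end{proof}

In particular, we can decide whether a given $\tau$ is $c$-certified.

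\section{Algorithms}

We keep Setup~\ref{Setup} in this section.

\subsection{Computing invariants}

The following is the analogue, for local systems, of reading Betti numbers from a zeta function \cite[Propositions 8.1 and~8.2]{PTvL15}.

\begin{lemma}\label{L:invariants}
Given an effective local system $V$ that is pure of weight $0$, one can compute $\dim V^{\pibar}$. If $V$ is semisimple, then one can also compute $\dim V^\pi$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{T:MO} to $V^\vee$ modulo $\varpi$. By Poincar\'e duality, this gives an upper bound $b$ for $\sum_i\dim\HH^i_c(\Xbar,V)$. The $L$-function $L(X,V,T)$ is a quotient of polynomials of degree at most $b$. So it is determined by its expansion modulo $T^{2b+1}$, which we compute from the Frobenius polynomials.

By Theorem~\ref{T:known}(a), the only contribution to $L(X,V,T)$ on the circle $|T|=q^{-d}$ comes from $\HH^{2d}_c(\Xbar,V)\simeq V^{\pibar}(-d)$. Hence $\dim V^{\pibar}$ is the number of poles on that circle, with multiplicity. If $V$ is semisimple, then $F$ acts semisimply on $V^{\pibar}$, and $\dim V^\pi$ is the order of the pole at $q^{-d}$.
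\end{proof}

\subsection{Computing local systems}

\begin{theorem}[Computing local systems]\label{T:list}
\hfill
\begin{enumerate}[\upshape (a)]
\item There is an algorithm that, given $(X,\phi,\ell,n,e)$ as in Setup~\ref{Setup}, returns a finite list of effective local systems containing each member of $\calL(n,e)$ exactly once, and nothing else.
\item There is an algorithm that, given $(X,\phi,\ell,n)$, returns one effective local system, with determinant of finite order, in each twist class of geometrically irreducible $\phi$-tame local systems of rank $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
\hfill
\begin{enumerate}[\upshape (a)]
\item Let $E$ and $\calP_x$ be as in Proposition~\ref{P:bounds}. Using Proposition~\ref{P:covers} and Theorem~\ref{T:MO}, compute
\[
 b=\max_\tau\sum_i\dim_{O_1}\HH^i(\Xbar,\End\tau),
\]
where $\tau$ ranges over the $\phi$-tame homomorphisms $\pi\to\GL_n(O_1)$. This $b$ can be used in Lemma~\ref{L:orthogonality} for every $\phi$-tame homomorphism $\pi\to\GL_n(O)$ that is pure of weight $0$. List the $\phi$-tame characters $\chi\colon\pi\to\mu_e(O)$. We treat them one at a time.

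For $m\ge1$, let $Z_m$ be the set of $\phi$-tame $\tau\colon\pi\to\GL_n(O_m)$ of determinant $\chi$ for which there exist $f_x\in\calP_x$, for all closed points $x$ of degree at most $m$, such that
\begin{itemize}
\item the Frobenius polynomial of $\tau$ at $x$ is congruent to $f_x$ modulo $\varpi^m$, and
\item the traces computed from the $f_x$ satisfy \eqref{E:moment} for $r\le m$.
\end{itemize}
By Proposition~\ref{P:covers}, the set $Z_m$ is finite and computable. Reduction maps $Z_{m+1}$ into $Z_m$.

We claim that $\varprojlim Z_m$ is the set of $\rho\colon\pi\to\GL_n(O)$ of determinant $\chi$ that define a member of $\calL(n,e)$. Every such $\rho$ lies in the limit, by Proposition~\ref{P:bounds}(d) and Lemma~\ref{L:orthogonality}(a). Conversely, let $\rho$ lie in the limit. Since $\calP_x$ is finite, $f_{\rho,x}$ belongs to $\calP_x$, and it is the only possible choice of $f_x$ once $m$ is large. So $\rho$ is pure of weight $0$ and satisfies \eqref{E:moment} for every $r$. By Lemma~\ref{L:orthogonality}(a), it is geometrically irreducible. This proves the claim.

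Let $B_m$ be the set of $\tau\in Z_m$ that are not $c$-certified for any $c$ with $3c+1\le m$. Using Lemma~\ref{L:Frobenius}, compute $B_1,B_2,\dots$, and stop at the first $m$ for which $B_m$ is empty. The $B_m$ form an inverse system of finite sets. If they were all nonempty, then their limit would contain a $\rho$ that is never certified, contrary to the claim and Proposition~\ref{P:complete}. So the computation stops.

For each $\tau\in Z_m$, Proposition~\ref{P:sound} now gives a member $\rho_\tau$ of $\calL(n,e)$. Every member of determinant $\chi$ is obtained: it has a model $\rho$ over $O$, the reduction $\tau$ of $\rho$ lies in $Z_m$, and $\rho$ is conjugate to $\rho_\tau$.

Each $\rho_\tau$ is effective. Indeed, each step of Lemma~\ref{L:Hensel}(a) can be carried out by taking the first suitable homomorphism in the list of Proposition~\ref{P:covers}, and the term of level $m'$ determines $\rho_\tau$ modulo $\varpi^{m'-c}$. Enough precision then singles out the Frobenius polynomial at $x$ in the finite set $\calP_x$. Finally, remove repetitions by applying Lemma~\ref{L:invariants} to $V^\vee\otimes V'$ for each pair $V,V'$ in the list.
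\item Apply (a) with $e=e_0$ as in Proposition~\ref{P:bounds}(a). Use Lemma~\ref{L:invariants} to keep one member of each geometric isomorphism class.\qedhere
\end{enumerate}
\end{proof}

\begin{corollary}\label{C:count}
\hfill
\begin{enumerate}[\upshape (a)]
\item Given $(X,\phi,\ell,n)$ and $r\ge1$, one can compute the number of irreducible $\phi$-tame local systems of rank $n$ on $\Xbar$ whose isomorphism class is fixed by $F^r$.
\item Suppose that $X$ is projective. Given a smooth geometrically connected curve $Y\subset X$ and an effective, geometrically irreducible local system $A$ on $Y$ with determinant of finite order, one can decide whether $A$ extends to $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
The local systems in (a) correspond to the twist classes in Theorem~\ref{T:list}(b) over $k_r$. In (b), any extension of $A$ is geometrically irreducible. So $A$ extends if and only if $A$ is geometrically isomorphic to $V|_Y$ for some $V$ in the list for $X$. Test this with Lemma~\ref{L:invariants} on $Y$.
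\end{proof}

\begin{remark}\label{R:induced}
An irreducible local system of rank $n$ is induced from a geometrically irreducible one on $X\times_kk_r$ for some $r\mid n$, by Clifford theory. Over $k_r$ it becomes a direct sum of geometrically irreducible local systems.
\end{remark}

\begin{remark}
In \cite{EK12}, ramification is bounded by a divisor at infinity. Deligne's theorem implies that the irreducible local systems of rank $n$ obeying such a bound are all $\phi$-tame for a single $\phi$. We do not give an algorithm for finding $\phi$ from the divisor.
\end{remark}

\subsection{Computing monodromy groups}

\begin{theorem}[Computing monodromy groups]\label{T:monodromy}
Let $V_1,\dots,V_s$ be effective, geometrically irreducible local systems on $X$ with determinants of finite order. Let $n_i$ be the rank of $V_i$, and let $L=\prod\GL_{n_i}$. Let $G\le G^+\le L_{\Qlbar}$ be the geometric and arithmetic monodromy groups of $\bigoplus V_i$. There is an algorithm that, given the $V_i$, returns equations over $\Qbar$ for a subgroup of $L$ that is $L(\Qlbar)$-conjugate to $G$, and likewise for $G^+$. It also returns a positive multiple of the index $(G^+:G)$.
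\end{theorem}

\begin{proof}
Let $\rho\colon\pi\to L(O)\le\GL_n(O)$ be the direct sum, over a common field $E$. By Theorem~\ref{T:known}, $G^0$ is semisimple. The group $G^+$ is reductive, and $G^+/G$ is commutative. Let $T$ be the radical of $G^+$, a torus. Then $T\cap G$ is finite, and it contains all commutators of elements of $G^+$ with elements of $T$. Since $T$ is connected, it is central in $G^+$, so it acts on each $V_i$ by scalars. The determinants have finite order, so $T=1$. Hence $(G^+)^0$ is semisimple, and therefore equal to $G^0$.

Let $\nu=\#\GL_n(O/\ell^2O)$. By Lemma~\ref{L:components}, both groups have at most $\nu$ components, and $(G^+:G)$ divides $\nu$. We now treat $G$; for $G^+$, replace $\pibar$ by $\pi$ throughout.

Form $W$ and $\Sigma$ from $L$ and $\nu$, as in Lemmas \ref{L:stabilizer} and~\ref{L:orbits}. Use quantifier elimination on \eqref{E:Sigma} to find equations over $\Qbar$ for the irreducible components $\Sigma_1,\dots,\Sigma_t$ of $\Sigma$. By Lemma~\ref{L:orbits} and the connectedness of $L$, these are disjoint closed $L$-orbits. By Lemma~\ref{L:stabilizer}, the point $\eps_G$ lies in one of them.

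Next, we show that $\eps_G$ can be computed to any precision. Through $\rho$, the space $W$ is an effective semisimple local system, pure of weight $0$. Compute $w=\dim W^G$ by Lemma~\ref{L:invariants}. Any element of $\rho(\pibar)$ modulo $\varpi^m$ can be lifted, one level at a time, to a computable element of $\rho(\pibar)$. In this way we enumerate a dense subset of $\rho(\pibar)$. For $\gamma_1,\dots,\gamma_j$ in this subset, consider
\[
 \alpha\colon W\to W^j,\quad v\mapsto(\gamma_iv-v)_i,
 \qquad\qquad
 \beta\colon W^j\to W,\quad(v_i)\mapsto\sum_i(\gamma_iv_i-v_i).
\]
We always have $\ker\alpha\supseteq\im\eps_G$ and $\im\beta\subseteq\ker\eps_G$, and equality holds in both for suitable $\gamma_i$. Search over tuples and precisions until each of $\alpha$ and $\beta$ is seen to have a nonzero minor of size $\dim W-w$. Then equality holds in both, and Cramer's rule gives bases of $\im\eps_G$ and $\ker\eps_G$, and hence $\eps_G$, to any precision.

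Evaluate the equations of the $\Sigma_i$ at $\eps_G$ with increasing precision. Discard $\Sigma_i$ as soon as one of its equations is seen to be nonzero. Eventually only the component containing $\eps_G$ remains. Choose a $\Qbar$-point $\eps$ of it, and return $H_\eps$. Since $\eps$ is conjugate to $\eps_G$, Lemma~\ref{L:stabilizer} shows that $H_\eps$ is conjugate to $G$.
\end{proof}

\begin{corollary}\label{C:inverse}
Given $(X,\phi,\ell)$ and a connected semisimple group $H$ over $\Qbar$, one can decide whether there is a $\phi$-tame homomorphism $\pi\to H(\Qlbar)$ with Zariski dense image.
\end{corollary}

\begin{proof}
Embed $H$ in some $L=\prod\GL_{n_i}$ by a sum of irreducible representations. Since $H$ has no nontrivial commutative quotient, any such homomorphism has dense image already on $\pibar$. It therefore gives an element of $\prod\calL(n_i,1)$. List these tuples by Theorem~\ref{T:list}, and compute their arithmetic monodromy groups by Theorem~\ref{T:monodromy}. Test by quantifier elimination whether any of them is $L$-conjugate to $H$.
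\end{proof}

\subsection{Exponential sums}

Let $f\colon Y\to X$ be a separated morphism of finite type. Let $h$ be a regular function on $Y$, and let $u$ be an invertible one. Let $\psi$ and $\lambda$ be characters of $k$ and $k^\times$ with values in $\Qbar^\times$. For $x\in X(k_r)$, define
\[
 S_r(x)=\sum_{y\in Y(k_r),\ f(y)=x}\psi\bigl(\operatorname{Tr}_{k_r/k}h(y)\bigr)\,\lambda\bigl(\operatorname{N}_{k_r/k}u(y)\bigr).
\]
With trivial characters, $S_r(x)$ is the number of points in a fiber. Let $\FF$ be the rank $1$ sheaf on $Y$ whose trace function is the summand. It has coefficients in the ring $O$ of an explicit field $E$.

\begin{theorem}[Computing Sato--Tate laws]\label{T:sums}
There is an algorithm that, given $(f,h,u,\psi,\lambda)$ and $\ell$, returns
\begin{itemize}
\item a dense open subvariety $U\subseteq X$ and an integer $a\ge1$,
\item effective local systems $V_1,\dots,V_s$ on $U\times_kk_a$ with determinants of finite order that are geometrically irreducible and pairwise geometrically nonisomorphic,
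\item finite sums $c_j(r)=\sum_i m_{ij}\alpha_{ij}^r$ with $m_{ij}\in\Z$ and $\alpha_{ij}\in\Qbar^\times$, and
\item a subgroup $G\le\prod\GL_{n_j}$ over $\Qbar$, where $n_j$ is the rank of $V_j$,
\end{itemize}
such that
\begin{equation}\label{E:decomposition}
 S_{ar}(x)=\sum_{j=1}^sc_j(r)\,t_{V_j}(x)\qquad\text{for all $r\ge1$ and $x\in U(k_{ar})$},
\end{equation}
and such that $G$ is, up to conjugacy, both the geometric and the arithmetic monodromy group of $\bigoplus V_j$. As $r\to\infty$, the distribution of $(\iota t_{V_j}(x))_j$ for $x\in U(k_{ar})$ tends to that of $(\tr g_j)_j$ for a Haar-random element $(g_j)$ of a maximal compact subgroup of $G(\C)$.
\end{theorem}

\begin{proof}
Use Theorem~\ref{T:MO} to compute the sheaves $R^if_!(\FF/\varpi\FF)$ on $\Xbar$. Find a dense open $U\subseteq X$ over which they are locally constant, and a connected finite \'etale cover $U_1\to U$ over which they are geometrically constant. Let $B$ be the sum of their ranks.

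By the long exact sequences, each $R^if_!(\FF/\varpi^m\FF)$ is locally constant on $U$, and is an iterated extension of subquotients of these sheaves. So the sheaves $R^if_!\FF\otimes\Qlbar$ are lisse on $U$, of total rank at most $B$, and their geometric monodromy on $U_1$ is pro-$\ell$. Let $a=B!$. Find a ramification datum $\phi$ for $U\times_kk_a$ that factors through $U_1$. By Remark~\ref{R:induced}, all irreducible constituents of these sheaves over $k_a$ are geometrically irreducible. They are $\phi$-tame.

Let $V_1,\dots,V_s$ be the local systems on $U\times_kk_a$ returned by Theorem~\ref{T:list}(b) for all ranks up to $B$. Every constituent is a twist of some $V_j$. So the trace formula gives \eqref{E:decomposition}, with unknown sums $c_j$ having at most $B$ terms each.

We recover the $c_j$ as in \cite[Section~2]{Del12}. By Lemma~\ref{L:orthogonality}, the functions $t_{V_j}$ on $U(k_{ar})$ are linearly independent for all large $r$. Search for $2B$ consecutive values of $r$ for which they are independent. For these $r$, evaluate $S_{ar}$ directly, and solve \eqref{E:decomposition} for the numbers $c_j(r)\in\Qbar$. A sequence satisfying a linear recurrence of order at most $B$ with nonzero characteristic roots is determined by $2B$ consecutive terms. Linear algebra therefore yields the minimal recurrence of $c_j$, and then the $\alpha_{ij}$ and $m_{ij}$. Discard the $V_j$ with $c_j=0$.

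Finally, use Theorem~\ref{T:monodromy} to compute $G$ and a multiple $\nu$ of $(G^+:G)$. Replace $a$ by $a\nu$, and each $\alpha_{ij}$ by $\alpha_{ij}^\nu$. Then the two monodromy groups agree. The last assertion is Deligne's equidistribution theorem \cite[3.5.3]{Del80}, in the form \cite[Theorem~9.2.6]{KS99}.
\end{proof}

\begin{corollary}\label{C:family}
Given a smooth proper morphism $f\colon Y\to X$ and $i\ge0$, one can compute the geometric monodromy group of $R^if_*\Qlbar$ up to conjugacy. The same holds for $R^if_*\FF\otimes\Qlbar$, for any $\FF$ as above.
\end{corollary}

\begin{proof}
This sheaf is lisse and pure of weight $i$ \cite[Section~3.3]{Del80}, while the $V_j$ have weight $0$. So the terms of $c_j$ whose bases have absolute value $q^{ai/2}$ come from this sheaf alone, and all have sign $(-1)^i$. The sum of their coefficients is $(-1)^i\mu_j$, where $\mu_j$ is the geometric multiplicity of $V_j$ in the sheaf. By geometric semisimplicity, the sheaf is geometrically isomorphic on $U$ to $\bigoplus V_j^{\oplus\mu_j}$. Restricting to $U$ does not change its geometric monodromy group, which is therefore the image of $G$ in this representation.
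\end{proof}

\begin{remark}
The same proof computes the generic geometric monodromy group whenever only one of the sheaves $R^if_!\FF\otimes\Qlbar$ is generically nonzero, and that one is generically pure. This is the case for Kloosterman sums, for example. For arbitrary $f$, constituents in different degrees may cancel. Theorem~\ref{T:sums} then describes the alternating sum, and we do not claim to compute the individual sheaves.
\end{remark}

\end{document}
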